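\documentclass[11pt,oneside]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{A Donaldson--Uhlenbeck--Yau theorem for Hilbert bundles}
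\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Kobayashi--Hitchin correspondence for holomorphic Hilbert bundles over compact K\"ahler manifolds of any dimension. A Hilbert bundle admits a Hermitian--Einstein metric if and only if it is polystable, with degrees measured as in Nevanlinna theory.

If the bundle is Hermitian--Einstein modulo the Macaev ideal and non-amenable at infinity, we show that it is enough to test the classical slope inequalities on coherent subsheaves of finite rank. Neither hypothesis can be dropped.

We also construct irreducible Hermitian--Einstein Hilbert bundles of every real slope on every polarized projective manifold of dimension at least two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Narasimhan and Seshadri \cite{NS} showed that the stable bundles on a compact Riemann surface are those which come from irreducible projective unitary representations. Donaldson \cite{Don85,Don87} and Uhlenbeck--Yau \cite{UY} found the form that this result takes in every dimension: a holomorphic vector bundle on a compact K\"ahler manifold carries a Hermitian--Einstein metric exactly when it is slope polystable.

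Liu and Ma \cite{LM25} took the subject to infinite rank. On a Riemann surface of positive genus, they completed a tower of stable bundles, whose slopes are convergents of an irrational number $\theta$, to a Hermitian--Einstein Hilbert bundle of slope $\theta$. They also raised the problem of higher dimensions, where the curvature has no a priori bound. In the sequel \cite{LM26} they point out that a working definition of stability for Hilbert bundles is missing. Indeed, a Hilbert bundle has no degree, and its subsheaves of finite rank may be too few to detect an obstruction.

We give such a definition and prove the correspondence in every dimension. The terms used in the following statements are defined in Section \ref{sub:def}.

\begin{thm}\label{thm:A}
Let $\E$ be a holomorphic Hilbert bundle over a compact K\"ahler manifold and let $\theta\in\R$. Then $\E$ admits a Hermitian--Einstein metric with constant $\theta$ if and only if it is Nevanlinna $\theta$-polystable.
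\end{thm}

The test objects here are line subbundles which are only piecewise holomorphic. Our second and deeper theorem returns to the test objects of Mumford and Takemoto. It says that coherent subsheaves are the only obstruction, once the equation is solved at infinity in the fibre and the bundle is non-amenable there.

\begin{thm}\label{thm:B}
Let $\E$ be a holomorphic Hilbert bundle over a compact K\"ahler manifold. Let $K$ be a metric on $\E$ which is asymptotically Hermitian--Einstein with constant $\theta$ and non-amenable at infinity.
\begin{enumerate}
\item $\E$ admits a Hermitian--Einstein metric with constant $\theta$ if and only if it is slope $\theta$-polystable.
\item If $\E$ is slope $\theta$-stable, there is exactly one such metric $H$ for which $K^{-1}H-1$ is compact.
\end{enumerate}
\end{thm}

In finite rank both hypotheses on $K$ are empty, and (1) is the theorem of Donaldson--Uhlenbeck--Yau. In infinite rank neither can be removed; see Section \ref{sec:final}.

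Our third theorem extends the existence of Hermitian--Einstein Hilbert bundles of irrational slope from curves to higher dimensions. It covers simply connected manifolds such as $\mathbb P^n$, where no example can come from the fundamental group.

\begin{thm}\label{thm:C}
Let $X$ be a projective manifold of dimension at least two, with a K\"ahler form whose class is a multiple of an ample class. For every $\theta\in\R$ there are nonzero Hermitian--Einstein Hilbert bundles $\F$ and $\F'$ with constant $\theta$ such that $\F$ has irreducible holonomy and $\F'$ satisfies \eqref{eq:gap} with $R=0$.
\end{thm}

The bundle $\F'$ always has infinite rank. So does $\F$, unless $\theta$ is one of the countably many slopes of ordinary bundles.

\subsection{Stability of Hilbert bundles}\label{sub:def}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$ and volume one. A holomorphic Hilbert bundle has a separable fibre $W$ and transition functions which are holomorphic in operator norm. A metric is locally a norm-smooth function with values in the positive invertible operators. Thus any two metrics are uniformly equivalent. Put
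\[
\Delta=\tfrac{\sqrt{-1}}{2\pi}\Lambda\partial\dbar,\qquad
\K_H=\tfrac{\sqrt{-1}}{2\pi}\Lambda F_H .
\]
We call $H$ \emph{Hermitian--Einstein with constant $\theta$} if $\K_H=\theta\,\mathrm{Id}$. In finite rank, $\theta$ is then the slope $\mu=\deg/\rk$.

Let $U$ be a geodesic ball with centre $x$ and radius below the injectivity radius. Its Green function $G_U$ and harmonic measure $\nu_U$ at $x$ satisfy
\begin{equation}\label{eq:green}
\int_{\partial U}\varphi\,d\nu_U=\varphi(x)+\int_UG_U\,\Delta\varphi .
\end{equation}
Fix a metric $K$ on $\E$. For a local holomorphic line subbundle $L$ with holomorphic frame $e$, let $\K_L=-\Delta\log|e|_K^2$ be its mean curvature.

\begin{defn}
Let $\ell\subset\E_x$ be a line. The \emph{chain} of length $0$ at $\ell$ is $\ell$ itself, and it has degree and volume $0$. A chain $\LL$ of length $N\ge1$ at $\ell$ consists of a ball $U$ with centre $x$, a holomorphic line subbundle $L\subset\E$ near $\overline U$ with $L_x=\ell$, and a chain $\LL_y$ of length $N-1$ at $L_y$ for each $y\in\partial U$. We set
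\[
\deg\LL=\int_UG_U\K_L+\int_{\partial U}\deg\LL_y\,d\nu_U,\qquad
\vol\LL=\int_UG_U+\int_{\partial U}\vol\LL_y\,d\nu_U .
\]
The functions integrated over $\partial U$ are required to be bounded and Borel, for every $K$.
\end{defn}

\begin{defn}
$\E$ is \emph{Nevanlinna $\theta$-polystable} if there is a constant $C$ such that all chains $\LL$ in $\E$ and $\LL'$ in $\E^*$ satisfy
\[
\deg\LL\le\theta\vol\LL+C,\qquad \deg\LL'\le-\theta\vol\LL'+C .
\]
\end{defn}

Like a Nevanlinna characteristic, the degree is independent of the metric up to a bounded error (Section \ref{sec:chains}). So this is a property of the holomorphic bundle over $(X,\omega)$. A chain which follows a global line subbundle $L$ has degree $\mu(L)\vol\LL+O(1)$.

\begin{defn}
$\E$ is \emph{slope $\theta$-stable} if every nonzero coherent subsheaf of $\E$ has slope $<\theta$, and every nonzero coherent subsheaf of $\E^*$ has slope $<-\theta$. It is \emph{slope $\theta$-polystable} if the weak inequalities hold, and every saturated coherent subsheaf which attains equality is a holomorphic direct summand.
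\end{defn}

\begin{defn}
Put $\Phi=\K_K-\theta$, and let $a_k$ be the supremum over $X$ of the $k$-th singular value of $\Phi$. We call $K$ \emph{asymptotically Hermitian--Einstein} with constant $\theta$ if
\begin{equation}\label{eq:mac}
\textstyle\sum_{k\ge1}a_k/k<\infty .
\end{equation}
We call $K$ \emph{non-amenable at infinity} if there are a constant $C$ and a continuous field $R$ of Hilbert--Schmidt operators such that
\begin{equation}\label{eq:gap}
\|u\|^2\le C\|\dbar u\|^2+\|Ru\|^2
\end{equation}
for all self-adjoint Hilbert--Schmidt endomorphisms $u$ of class $W^{1,2}$. Here $\|u\|^2=\int_X\tr u^*u$.
\end{defn}

\begin{rem}
Condition \eqref{eq:mac} is the one which defines the Macaev ideal. It holds if $\Phi$ is bounded in some Schatten class. For a flat unitary bundle, \eqref{eq:gap} with $R=0$ expresses that the monodromy is non-amenable in the sense of Bekka \cite{Bek}. Both conditions survive the addition of a summand of finite rank, and the addition to $\dbar$ of a form which is smooth with values in a Schatten class. For example, Theorem \ref{thm:B} applies to every extension of the bundle $\F'$ of Theorem \ref{thm:C} by an ordinary vector bundle.
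\end{rem}

We briefly describe the proofs. An operator-valued Liouville theorem yields a gradient estimate which needs neither the rank nor the full curvature. Donaldson's flow therefore exists on every Hilbert bundle. Degrees of chains control its growth, and a convexity argument turns a bounded flow into a solution. This proves Theorem \ref{thm:A}.

For Theorem \ref{thm:B} we solve a perturbed equation. A De Giorgi iteration on the spectrum of the solutions shows that only boundedly many eigenvalues can degenerate. Their spectral projections may still escape to infinity in the fibre, so we take their limit in an ultrapower of $\E$. We prove that the limit is a coherent subsheaf, and we use \eqref{eq:gap} to bring it back into $\E$.

For Theorem \ref{thm:C} we deform a stable bundle with operator coefficients, and we use Cuntz isometries to shift its slope.

\subsection{Comparison with results in the literature}

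The papers \cite{LM25,LM26} construct particular Hilbert bundles on curves, and prove simplicity and uniqueness for almost every $\theta$. By Theorem \ref{thm:A} these bundles are polystable in our sense. They do not satisfy \eqref{eq:gap}, so Theorem \ref{thm:B} concerns a different class. The bundles of Theorem \ref{thm:C} are not built from towers, and we do not decide which towers in higher dimensions have smooth completions.

Lempert developed maximum principles and potential theory for metrics on Hilbert bundles \cite{Lem15,Lem17}. He solved the Dirichlet problem for flat metrics on the disc, and Wu \cite{Wu} did so on Riemann surfaces with boundary. Stability does not enter in these problems.

Several of our tools are adapted from finite rank. The flow and the blow-up argument come from \cite{Don85}. The perturbation method and weakly holomorphic projections come from \cite{UY}, and the identity in Lemma \ref{lem:energy} is of the kind used in \cite{UY,Sim}. Barrier metrics for a related flow appear in \cite{XYY}. Brownian averages are compared with slopes of flat bundles in \cite{DD}. Theorem \ref{thm:B} is analogous to the theorems of Simpson \cite{Sim} and Mochizuki \cite{Moc} on noncompact manifolds, with the noncompactness moved from the base to the fibre.

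\medskip
\noindent\textbf{Outline of the paper.} Section \ref{sec:flow} treats the heat flow, and Section \ref{sec:chains} proves Theorem \ref{thm:A}. Section \ref{sec:sheaves} extends the regularity theorem of Uhlenbeck and Yau to Hilbert bundles. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:slope} and \ref{sec:exist}. Section \ref{sec:final} contains two counterexamples.

\medskip
\noindent\textbf{Notation and Conventions.} The operator norm is $|\cdot|_\rho$ and the Hilbert--Schmidt norm is $|\cdot|_2$. Pointwise formulas are written in holomorphic coordinates with $\Delta=\sum_j\partial_j\partial_{\bar j}$ at the given point, and $|\dbar u|_2^2=\sum_j|\nabla_{\bar j}u|_2^2$. Linear elliptic and parabolic estimates in H\"older norms hold for operator-valued functions, as one sees by applying the scalar estimates to matrix coefficients.

We fix a free ultrafilter on $\mathbb N$, and $\lim_i$ is the limit along it. The Hilbert ultrapower $\hat W$ consists of classes of bounded sequences in $W$. A bounded sequence of operators defines an operator $[T_i]$ on $\hat W$ with
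\[
|[T_i]|_\rho=\lim_i|T_i|_\rho,\qquad |[T_i]|_2\le\lim_i|T_i|_2 .
\]
Constant sequences turn $\E$ into a holomorphic Hilbert bundle $\hat\E$ with fibre $\hat W$, and metrics and endomorphisms of $\E$ extend to it. On $\hat\E$, the top of the spectrum of a self-adjoint endomorphism of $\E$ is an eigenvalue. There is a holomorphic orthogonal splitting $\hat\E=\E\oplus\E^\perp$, where $\E^\perp$ comes from weakly null sequences. Compact endomorphisms of $\E$ vanish on $\E^\perp$.

\section{Estimates for the heat flow}\label{sec:flow}

Fix a metric $K$, a number $\theta$, and $\ep\ge0$. For a metric $H$ write
\[
h=K^{-1}H,\qquad Z=\K_H-\theta+\ep(h-h^{-1}).
\]
We study the flow
\begin{equation}\label{eq:flow}
H^{-1}\partial_tH=-Z,\qquad H(0)=K .
\end{equation}
The dual metrics solve the same equation on $\E^*$, with $-\theta$ in place of $\theta$.

\begin{thm}\label{thm:flow}
The flow \eqref{eq:flow} has a smooth solution for all $t\ge0$.
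\begin{enumerate}
\item If $\ep=0$ and $C^{-1}K\le H(t)\le CK$ for all $t$, then $\E$ admits a Hermitian--Einstein metric with constant $\theta$.
\item If $\ep>0$, then $H(t)$ converges to a smooth solution $H_\ep$ of $Z=0$. If $\Phi=\K_K-\theta$ is compact, so is $K^{-1}H_\ep-1$.
\end{enumerate}
\end{thm}

In a holomorphic trivialization, $\K_H=-\sum_j\partial_{\bar j}(H^{-1}\partial_jH)$. Hence
\begin{equation}\label{eq:local}
\Delta H=\sum_j(\partial_jH)^*H^{-1}\partial_jH-H\K_H,\qquad \Delta H^{-1}\ge\K_HH^{-1}.
\end{equation}
A nonvanishing local holomorphic section $e$ satisfies
\begin{equation}\label{eq:bochner}
\Delta\log|e|_H^2\ge-\langle\K_He,e\rangle_H/|e|_H^2,
\end{equation}
with equality where $\nabla^He=0$. Every vector $\xi\in\E_x$ extends to a local holomorphic section with $\nabla^He(x)=0$, namely
\begin{equation}\label{eq:section}
e(z)=\xi-\sum_j(z_j-x_j)(H^{-1}\partial_jH)(x)\,\xi .
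\end{equation}

\begin{lem}\label{lem:grad}
A family of metrics with $C^{-1}K\le H\le CK$ and $|\K_H|_\rho\le C$ is bounded in $C^1$.
\end{lem}

\begin{proof}
Otherwise there are $H_i$ in the family with $m_i=\sup|\nabla h_i|_\rho\to\infty$, attained at points $x_i\to x$. In a holomorphic trivialization near $x$, put $G_i(z)=H_i(x_i+z/m_i)$. Then $G_i$, $G_i^{-1}$ and $dG_i$ are uniformly bounded on balls exhausting $\C^n$, and $|dG_i(0)|_\rho\ge c>0$. The rescaled Laplacians $\Delta_i$ converge to the Euclidean one. By \eqref{eq:local}, $\Delta_iG_i$ is bounded, and both $\Delta_iG_i$ and $\Delta_iG_i^{-1}$ are at least $-Cm_i^{-2}$. So $G_i$ is locally bounded in $C^{1,1/2}$. It follows that $G(z)=[G_i(z)]$ is a $C^1$ function on $\C^n$ with $dG(0)\ne0$. Moreover $\langle Gv,v\rangle$ and $\langle G^{-1}v,v\rangle$ are bounded and subharmonic for all $v\in\hat W$.

The average $A_r(z)$ of $G$ over the ball $B_r(z)$ increases with $r$. It converges strongly to an operator $G_\infty\ge G(z)$, which does not depend on $z$ because $G$ is bounded. Fix $v$ and put $w=G_\infty v$. The nonnegative function
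\[
\varphi=\langle G^{-1}(w-Gv),w-Gv\rangle=\langle G^{-1}w,w\rangle+\langle Gv,v\rangle-2\operatorname{Re}\langle v,w\rangle
\]
is subharmonic. As $0\le G_\infty-G\le C$, we have $\varphi\le C\langle(G_\infty-G)v,v\rangle$. So the averages of $\varphi$ over large balls tend to zero, and $\varphi\equiv0$. Thus $G\equiv G_\infty$, a contradiction.
\end{proof}

\begin{lem}\label{lem:max}
Along \eqref{eq:flow}, an inequality $Z\le c$ or $Z\ge -c$ at $t=0$, with $c\ge0$, persists with $ce^{-2\ep t}$ in place of $c$. If $\ep=0$, two solutions with $H'(0)\le H(0)$ satisfy $H'(t)\le H(t)$.
\end{lem}

\begin{proof}
We work on $\hat\E$, where the maxima below are attained on each finite time interval. With $\nabla$ the Chern connection of $H$,
\[
\partial_tZ=\sum_j\nabla_{\bar j}\nabla_jZ-\ep(hZ+Zh^{-1}).
\]
Let $\eta>0$. Suppose that $e^{2\ep t}\langle Z\xi,\xi\rangle_H/|\xi|^2_H-\eta t$ has a positive maximum at a time $t>0$ and a unit vector $\xi$. Then $Z\xi=\lambda\xi$ with $\lambda>0$, and the time derivative of the quotient is $\langle(\partial_tZ)\xi,\xi\rangle_H$. Extend $\xi$ by radial parallel transport. Since $\langle[\K_H,Z]\xi,\xi\rangle_H=0$, we get
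\[
\Big\langle\sum_j(\nabla_{\bar j}\nabla_jZ)\xi,\xi\Big\rangle_H=\Delta\langle Z\xi,\xi\rangle_H\le0 .
\]
As $h+h^{-1}\ge2$, it follows that $\langle(\partial_tZ)\xi,\xi\rangle_H\le-2\ep\lambda$. This contradicts maximality in $t$. The same argument applies to $-Z$.

For the second claim, suppose that $\log(|\xi|^2_{H'}/|\xi|_H^2)-\eta t$ has a maximum at a time $t>0$. Extend $\xi$ by \eqref{eq:section}. At that point \eqref{eq:bochner} gives
\[
(\partial_t-\Delta)\log|e|^2_{H'}\le\theta=(\partial_t-\Delta)\log|e|_H^2,
\]
which is impossible.
\end{proof}

\begin{lem}\label{lem:weak}
The Hermitian form $Q(H)=H(\K_H-\theta)$ is convex in $H$. Let $H_i\ge cK$ be bounded in every $C^k$, with $Q(H_i)\le o(1)K$. Then $H=\lim_iH_i$, taken in the weak operator topology, is a smooth metric with $\K_H\le\theta$.
\end{lem}

\begin{proof}
The $C^k$ bounds pass to the limit, and the derivatives of $H$ are the weak limits of those of $H_i$. By \eqref{eq:local},
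\[
\langle Q(H)\xi,\xi\rangle=\sup_{\zeta_1,\dots,\zeta_n}\Big(-\langle(\Delta H+\theta H)\xi,\xi\rangle+\sum_j\big(2\operatorname{Re}\langle\partial_jH\,\xi,\zeta_j\rangle-\langle H\zeta_j,\zeta_j\rangle\big)\Big).
\]
This is a supremum of weakly continuous linear functions of the $2$-jet of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Short time existence is classical in finite rank. In infinite rank, Kuiper's theorem \cite{Kui} provides a smooth unitary trivialization of $(\E,K)$. In it the flow reads $\partial_th=\Delta h+G(x,h,dh)$, where $G$ is smooth and preserves self-adjointness. Picard iteration in $C^1$ with the scalar heat kernel gives a unique smooth solution, for a time which depends only on bounds for $h$, $h^{-1}$ and $dh$. Every term of $G$ other than $-\Phi$ contains $h-1$ or $dh$ as a factor. So $h-1$ remains compact if $\Phi$ is compact.

By Lemma \ref{lem:max}, $Z$ has $H$-norm at most $Ce^{-2\ep t}$. Hence $h$, $h^{-1}$ and $\K_H$ are bounded on finite time intervals. Lemma \ref{lem:grad} bounds $dh$, and the solution continues for all time. If $h$ and $h^{-1}$ are bounded for all time, then Lemma \ref{lem:grad} and parabolic estimates bound all derivatives of $h$ for all time. For $\ep>0$ the decay of $Z$ makes $H(t)$ converge in norm, and (2) follows.

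For (1), put $\overline H_i=\frac1i\int_0^iH(t)\,dt$. By convexity, $Q(\overline H_i)\le(K-H(i))/i$. Lemma \ref{lem:weak} gives a metric $H'$ with $\K_{H'}\le\theta$ and $H'\le CK$. By Lemma \ref{lem:max}, the flow $H'(t)$ starting at $H'$ is increasing and lies below $CH(t)$. So it converges strongly at each point to a metric $H_\infty$. All its derivatives are uniformly bounded. Therefore $H_\infty$ is smooth, the space derivatives converge strongly too, and $\partial_tH'\to0$ weakly. Thus $Q(H_\infty)=0$.
\end{proof}

\section{Chains of line subbundles and convergence of metrics}\label{sec:chains}

Let $K$ and $H$ be two metrics. For a line $\ell=\C\xi$ put $\phi(\ell)=\log(|\xi|^2_K/|\xi|_H^2)$. This is a bounded function. If $e$ is a holomorphic frame of $L$ near $\overline U$, then \eqref{eq:green} gives
\begin{equation}\label{eq:step}
\int_UG_U\K_L=\phi(L_x)-\int_{\partial U}\phi(L_y)\,d\nu_U+\Big(\log|e(x)|^2_H-\int_{\partial U}\log|e|_H^2\,d\nu_U\Big).
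\end{equation}
The bracket is the contribution of $(U,L)$ to the degree computed with $H$. The other terms telescope along a chain. So the degrees of a chain for $K$ and for $H$ differ by at most $\sup\phi-\inf\phi$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $\K_H=\theta$. By \eqref{eq:bochner}, every local line subbundle has mean curvature at most $\theta$ for $H$. So $\deg\LL\le\theta\vol\LL$ for this metric, and likewise on $\E^*$.

Conversely, let $\E$ be Nevanlinna $\theta$-polystable with constant $C$. Let $H(t)$ solve \eqref{eq:flow} with $\ep=0$, and put $\phi_t(\C\xi)=\log(|\xi|^2_K/|\xi|^2_{H(t)})$. Fix $T>0$, and let $\tau=T/N$ with $N$ large. Given $t\in[\tau,T]$ and a line $\ell=\C\xi\subset\E_x$, let $U$ be the ball about $x$ with $\int_UG_U=\tau$. Its radius is $O(\tau^{1/2})$. Let $L$ be spanned by the section \eqref{eq:section} for $H(t)$. We use a chart from a fixed finite atlas, chosen as a Borel function of $x$. At $x$ we have $(\partial_t-\Delta)\log|e|^2_{H(t)}=\theta$. Hence \eqref{eq:green} and Taylor's formula give
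\[
\int_{\partial U}\log|e|^2_{H(t-\tau)}\,d\nu_U=\log|\xi|^2_{H(t)}-\theta\tau+O(\tau^{3/2}),
\]
uniformly in $\ell$ and $t\le T$. Subtracting this from \eqref{eq:green} for $\log|e|^2_K$, we obtain
\[
\phi_t(\ell)=\int_UG_U\K_L-\theta\tau+\int_{\partial U}\phi_{t-\tau}(L_y)\,d\nu_U+O(\tau^{3/2}).
\]
Apply this construction for $t=T,T-\tau,\dots,\tau$. It produces a chain $\LL$ at $\ell$ of volume $T$. Since $\phi_0=0$,
\[
\phi_T(\ell)=\deg\LL-\theta\vol\LL+O(T\tau^{1/2})\le C+O(T\tau^{1/2}).
\]
Letting $N\to\infty$ gives $H(T)\ge e^{-C}K$. The same argument on $\E^*$ gives $H(T)\le e^CK$. Now apply Theorem \ref{thm:flow}(1).
\end{proof}

\begin{cor}
The flat bundle of a uniformly bounded representation of $\pi_1(X)$ on a Hilbert space admits a Hermitian--Einstein metric with constant $0$.
\end{cor}

\begin{proof}
The norm $\sup_\gamma|\gamma\xi|$ is parallel and uniformly equivalent to $K$. Its logarithm is subharmonic along holomorphic sections. Use it in place of $H$ in \eqref{eq:step}. Then the bracket is nonpositive, so degrees of chains are bounded above. The same holds for the dual.
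\end{proof}

When $\pi_1(X)$ contains a nonabelian free group, there are such representations which are not similar to unitary ones \cite{Pis}.

\section{Coherent subsheaves of Hilbert bundles}\label{sec:sheaves}

In this section the fibre of $\E$ need not be separable. A \emph{weakly holomorphic projection} is a Hilbert--Schmidt endomorphism $\pi$ of class $W^{1,2}$ with $\pi=\pi^*=\pi^2$ and $(1-\pi)\dbar\pi=0$. Its rank $|\pi|_2^2$ is an integer-valued $W^{1,1}$ function, so it is constant.

\begin{thm}\label{thm:reg}
Every weakly holomorphic projection is almost everywhere the orthogonal projection onto a saturated coherent subsheaf.
\end{thm}

When the ambient bundle has finite rank, this is the regularity theorem of Uhlenbeck and Yau \cite{UY,UY89}; see also \cite{Pop}. Their theorem is local, and we use the following case: a weakly holomorphic projection of rank one in the trivial bundle $\C^N$ over a ball is the projection onto $\C g$, for a holomorphic map $g$ to $\C^N$ whose zero set has codimension at least two.

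\begin{lem}\label{lem:CW}
Let $L$ be a line bundle, and let $g:L\to\Lambda^r\E$ be holomorphic, with decomposable values and with zero set of codimension at least two. Then $S_g=\{e\in\OO(\E):e\wedge g=0\}$ is a saturated coherent subsheaf of rank $r$. The orthogonal projection $\pi$ onto it is of class $W^{1,2}$, and
\begin{equation}\label{eq:CW}
\deg S_g=\int_X\tr(\pi\K_K)-\|\dbar\pi\|^2 .
\end{equation}
Every nonzero coherent subsheaf $S$ lies in some $S_g$ of the same rank, and $\deg S\le\deg S_g$.
\end{lem}

\begin{proof}
Locally, the zero set of $g$ is defined by finitely many of its coordinates. So there is a coordinate projection $P$ of finite rank such that $g'=(\Lambda^rP)g$ vanishes only in codimension at least two. The map $P:S_g\to S_{g'}$ is an isomorphism away from that set. By Hartogs' theorem it is an isomorphism everywhere. Thus $S_g$ is coherent, and $\det S_g=L$.

In a local frame of $L$ the function $\log|g|_K^2$ is quasi-plurisubharmonic. So its Laplacian is a measure which does not charge sets of complex codimension two. Away from the zeros of $g$, this measure equals $|\dbar\pi|_2^2-\tr(\pi\K_K)$ by the Gauss--Codazzi equation. This gives $\pi\in W^{1,2}$ and \eqref{eq:CW}.

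Finally, let $S$ be coherent of rank $r$. The inclusion induces a map $\det S\to\Lambda^r\E$, which is nonzero by Cramer's rule. Let $D$ be the divisorial part of its zeros. We obtain $g$ with $L=\det S\otimes\OO(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $r\ge1$ be the rank of $\pi$. It suffices to find, near each point, a holomorphic section $g$ of $\Lambda^r\E$ which spans $\Lambda^r(\operatorname{im}\pi)$ almost everywhere and vanishes only in codimension at least two. Two such sections differ by a unit, so they glue to a map as in Lemma \ref{lem:CW}.

Work on a ball, in a holomorphic trivialization, with the constant metric on the fibre and the Euclidean Laplacian $\Delta$. The new orthogonal projection onto $\operatorname{im}\pi$ is $\pi(1+\pi-\pi^\dagger)^{-1}$, where $\dagger$ is the new adjoint. Let $p$ be its $r$-th exterior power. Weak holomorphicity means that the map to the Grassmannian has complex linear differential almost everywhere. So by the chain rule $p$ is a weakly holomorphic projection of rank one. Its ranges lie in a separable subspace, which we identify with $\ell^2$. Write $\varepsilon(p)=|\dbar p|_2^2\in L^1$.

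\emph{Step 1. A Poincar\'e--Lelong identity} (compare \cite{Pop}). We have $[p,dp]=\dbar p-\partial p$. Applying $d$ gives $\partial\dbar p=dp\wedge dp$ in the sense of distributions. For a bounded invertible operator $T$, let $p_T$ be the projection onto $T(\operatorname{im}p)$, and put $\rho_T=\tr(T^*Tp)$. This function is bounded above and below, and $\Delta\rho_T\in L^1$. Hence
\[
\Delta\log\rho_T=\rho_T^{-1}\Delta\rho_T-\rho_T^{-2}|\partial\rho_T|^2 ,
\]
and the right side is a pointwise function of $p$ and $dp$. At almost every point, the $1$-jet of $p$ is that of the projection onto $\C v$ for some holomorphic $v$. For such a projection, $\rho_T=|Tv|^2/|v|^2$ and $\varepsilon(p)=\Delta\log|v|^2$. Therefore
\[
\Delta\log\rho_T=\varepsilon(p_T)-\varepsilon(p).
\]
Let $\psi\in L^1$ be a potential with $\Delta\psi=\varepsilon(p)$. Then $\log\rho_T+\psi$ is subharmonic, with Laplacian $\varepsilon(p_T)$.

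\emph{Step 2. Finite dimensional projections.} Let $P_N$ be the projection onto the first $N$ coordinates, and put $\rho_N=\tr(P_Np)$. We may assume that $\rho_1>0$ on a set of positive measure. Take $T=P_N+\eta(1-P_N)$ and let $\eta\downarrow0$. The functions $\log\rho_T+\psi$ decrease to $w_N=\log\rho_N+\psi$, which is therefore subharmonic and locally integrable. In particular $\rho_N>0$ almost everywhere, and $\varepsilon(p_T)\to\Delta w_N$ as measures. So $p_T$ converges, almost everywhere and weakly in $W^{1,2}_{loc}$, to the projection $q_N$ onto $P_N(\operatorname{im}p)$. It follows that $q_N$ is weakly holomorphic and $\varepsilon(q_N)\le\Delta w_N$.

By the theorem of Uhlenbeck and Yau, $q_N$ is the projection onto $\C g^N$, where $g^N=(g^N_1,\dots,g^N_N)$ is holomorphic and has no common divisor. As in Lemma \ref{lem:CW}, $\varepsilon(q_N)=\Delta\log|g^N|^2$. Since $\rho_1/\rho_N=|g_1^N|^2/|g^N|^2$, we obtain
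\[
\Delta w_1=\Delta\big(w_N-\log|g^N|^2\big)+\Delta\log|g_1^N|^2\ge\Delta\log|g_1^N|^2 .
\]

\emph{Step 3. A common denominator.} The divisor of $g_1^N$ is the least common polar divisor of the functions $f_a=g_a^N/g_1^N$, $a\le N$, and these functions do not depend on $N$. So the divisors increase with $N$. By Step 2 their mass is locally bounded. By Lelong's lower bound for the volume of a hypersurface, they are constant on a smaller ball from some $N_0$ on. On that ball every $g_a=g_1^{N_0}f_a$ is holomorphic, and
\[
\log\sum_{a\le N}|g_a|^2\le\log|g_1^{N_0}|^2-\log\rho_1\in L^1_{loc}.
\]
The left side is plurisubharmonic, so it is locally bounded above uniformly in $N$. Thus $g=(g_a)$ is holomorphic with values in $\ell^2$. It has the required properties.
\end{proof}

\section{Slope stability and estimates for perturbed metrics}\label{sec:slope}

In this section $K$ satisfies \eqref{eq:mac} and \eqref{eq:gap}. Until the last proof, $\E$ has infinite rank. Let $H_\ep$, $0<\ep\le1$, be the metrics of Theorem \ref{thm:flow}(2), and write $H_\ep=Ke^{-s}$. Then $s$ is compact and self-adjoint, and
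\begin{equation}\label{eq:pert}
\K_{H_\ep}-\theta=\ep(e^s-e^{-s}).
\end{equation}
The main estimate is the following.

\begin{thm}\label{thm:C0}
If every nonzero coherent subsheaf of $\E$ has slope $<\theta$, then $s\le C$ with $C$ independent of $\ep$.
\end{thm}

For $t,\delta>0$, a \emph{cutoff of type $(t,\delta)$} is a smooth function $f$ which increases from $0$ to $1$, with $f'\le1/\delta$ and $f'$ supported in $(t,t+2\delta)$.

\begin{lem}\label{lem:energy}
Let $K'$ and $H=K'e^{-s}$ be any two metrics with $s$ compact. Let $f$ be a cutoff of type $(t,\delta)$, and put $u=f(s)$. At each point let $(e_a)$ be a $K'$-orthonormal eigenbasis of $s$, with eigenvalues $\lambda_a$. Then, with $\nabla$ the connection of $K'$,
\begin{equation}\label{eq:energy}
\int_X\tr\big(u(\K_{K'}-\K_H)\big)=\int_X\sum_{j,a,b}w_{ab}\,|\langle(\nabla_{\bar j}u)e_a,e_b\rangle|^2,\qquad
w_{ab}=\frac{e^{\lambda_a-\lambda_b}-1}{f(\lambda_a)-f(\lambda_b)} .
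\end{equation}
Here $w_{ab}=1/f'(\lambda_a)$ if $\lambda_a=\lambda_b$, and terms with infinite weight vanish. Moreover $w_{ab}\ge1-e^{-\delta}$.
\end{lem}

\begin{proof}
The part of the spectrum near the support of $f$ locally defines a smooth subbundle of finite rank. So $u$ is smooth and of finite rank. With $h=e^{-s}$ we have $\K_{K'}-\K_H=\sum_j\nabla_{\bar j}(h^{-1}\nabla_jh)$. After integration by parts, the left side of \eqref{eq:energy} is $-\int\sum_j\tr(\nabla_{\bar j}u\cdot h^{-1}\nabla_jh)$. In the eigenbasis,
\[
(\nabla_ju)_{ab}=\frac{f(\lambda_a)-f(\lambda_b)}{\lambda_a-\lambda_b}(\nabla_js)_{ab},\qquad
(h^{-1}\nabla_jh)_{ab}=-\frac{e^{\lambda_a-\lambda_b}-1}{\lambda_a-\lambda_b}(\nabla_js)_{ab},
\]
and $\nabla_{\bar j}u=(\nabla_ju)^*$. This gives \eqref{eq:energy}. With $d=|\lambda_a-\lambda_b|$, the bound follows from
\[
|e^{\lambda_a-\lambda_b}-1|\ge1-e^{-d}\ge(1-e^{-\delta})\min(1,d/\delta)\ge(1-e^{-\delta})|f(\lambda_a)-f(\lambda_b)| .\qedhere
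\]
\end{proof}

Take $K'=K$ and $H=H_\ep$. By \eqref{eq:pert}, $\tr(u(\K_{H}-\theta))\ge0$. Hence
\begin{equation}\label{eq:key}
(1-e^{-\delta})\|\dbar u\|^2\le\int_X\sum_{j,a,b} w_{ab}|\langle(\nabla_{\bar j}u)e_a,e_b\rangle|^2\le\int_X\tr(u\Phi).
\end{equation}
Let $\sigma$ be the piecewise linear function with $\sigma(k)=a_1+\dots+a_k$ and $\sigma(0)=0$. It is concave. Condition \eqref{eq:mac} gives $\sum_k2^{-k}\sigma(2^k)<\infty$, and in particular $\sigma(r)=o(r)$. For $t>0$ put
\[
\NN(t)=\int_X\#\{a:\lambda_a>t\}<\infty .
\]

\begin{lem}\label{lem:DG}
For each $t>0$, the number $\NN(t)$ is bounded independently of $\ep$.
\end{lem}

\begin{proof}
If $\Phi=0$, then $s=0$. Otherwise let $u=f(s)$ for a cutoff of type $(t',\delta)$ with $\delta\le1$. Since $0\le u\le1$, we have $\tr(u\Phi)\le\sigma(\rk u)$ and $\|Ru\|\le\|R\|$. Combining \eqref{eq:gap}, \eqref{eq:key} and Jensen's inequality, we get
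\[
\NN(t'+2\delta)\le\|u\|^2\le C_1\delta^{-1}\sigma(\NN(t'))+C_1 .
\]
Put $\delta_k=C_12^{1-k}\sigma(2^{k+1})$, which is summable. Choose $k_0$ with $2^{k_0-1}\ge C_1$ and $\sum_{k\ge k_0}2\delta_k<\min(1,t/2)$. For $k\ge k_0$, the inequality $\NN(t')\le2^{k+1}$ implies $\NN(t'+2\delta_k)\le2^k$. Starting from the finite number $\NN(t/2)$, finitely many such steps give $\NN(t)\le2^{k_0}$.
\end{proof}

\begin{lem}\label{lem:top}
The top $\lambda\ge0$ of the spectrum of $s$ satisfies $\sup_X\lambda\le\int_X\lambda+C$, with $C$ independent of $\ep$.
\end{lem}

\begin{proof}
At a point where $\lambda>0$, extend a top eigenvector by \eqref{eq:section} for $H_\ep$. The function $\varphi=\log(|e|_K^2/|e|^2_{H_\ep})$ touches $\lambda$ from below. By \eqref{eq:bochner} and \eqref{eq:pert}, $\Delta\varphi\ge-a_1$ at the point. Where $\lambda=0$, the constant $0$ touches from below. Hence $\Delta\lambda\ge-a_1$ in the sense of distributions. Now use the Green function of $X$.
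\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C0}]
Suppose that $m_i=\sup_X\lambda\to\infty$ along a sequence $\ep_i$. Denote the corresponding endomorphisms by $s_i$.

\emph{Step 1. Approximate projections.} Divide $[1,m_i/2]$ into $\lfloor\sqrt{m_i}\rfloor$ equal intervals. As $\NN(1)\le C$, one of them, say $[t_i,t_i+2\delta_i]$, satisfies
\[
\NN(t_i)-\NN(t_i+2\delta_i)\to0,\qquad\delta_i\to\infty .
\]
Let $u_i=f_i(s_i)$ for a cutoff of type $(t_i,\delta_i)$. By Lemma \ref{lem:top}, $\lambda>m_i/2$ on a set whose measure tends to $1$. Together with \eqref{eq:key} this gives
\begin{gather}
\int_X\tr u_i\le C,\qquad\|u_i^2-u_i\|\to0,\qquad\int_X|u_i|_\rho\to1,\label{eq:u1}\\
(1-o(1))\|\dbar u_i\|^2\le\int_X\tr(u_i\Phi)\le C.\label{eq:u2}
\end{gather}
Let $Y_i$ be the set where $s_i$ has an eigenvalue in $(t_i,t_i+2\delta_i]$. Its measure tends to zero. Outside $Y_i$, the nonzero entries of $(1-u_i)\dbar u_i$ occur in \eqref{eq:key} with weights at least $e^{2\delta_i}-1$. On $Y_i$ we use \eqref{eq:u2} and the Cauchy--Schwarz inequality. We conclude that
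\begin{equation}\label{eq:u3}
\int_X|(1-u_i)\dbar u_i|_2\to0 .
\end{equation}

\emph{Step 2. The limit in $\hat\E$.} Let $J_\eta=\exp(-\eta^2\nabla^*\nabla)$ act on square integrable Hilbert--Schmidt endomorphisms. It preserves self-adjointness and does not increase $\|\nabla u\|$, which for self-adjoint $u$ is a fixed multiple of $\|\dbar u\|$. We have $\|J_\eta u_i-u_i\|\le C\eta$. For fixed $\eta$, elliptic regularity shows that $J_\eta u_i$ is bounded in every $C^k$, in Hilbert--Schmidt norm. Hence $\pi_\eta=[J_\eta u_i]$ is a smooth Hilbert--Schmidt endomorphism of $\hat\E$.

For bounded equicontinuous sequences, $\lim_i$ commutes with integration. Therefore
\[
\|\pi_\eta-\pi_{\eta'}\|\le C(\eta+\eta'),\qquad\|\dbar\pi_\eta\|\le\lim_i\|\dbar u_i\| .
\]
So $\pi_\eta$ converges in $L^2$, as $\eta\to0$, to a self-adjoint $\pi\in W^{1,2}$ with $\|\dbar\pi\|\le\lim_i\|\dbar u_i\|$. By \eqref{eq:u1},
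\[
\int_X|\pi_\eta^2-\pi_\eta|_2=O(\eta),\qquad\int_X|\pi_\eta|_\rho=1+O(\eta).
\]
Thus $\pi$ is a projection, of constant rank $r\ge1$.

If the operators $\zeta_i$ have bounded rank and norm, then $\tr([T_i][\zeta_i])=\lim_i\tr(T_i\zeta_i)$ for every bounded sequence $T_i$. Hence
\begin{equation}\label{eq:test}
\int_X\tr(\pi[\zeta_i])=\lim_i\int_X\tr(u_i\zeta_i)
\end{equation}
for endomorphisms $\zeta_i$ of bounded rank which are bounded in $C^1$. By uniform approximation and \eqref{eq:u1}, the identity \eqref{eq:test} also holds when $\zeta_i$ is a fixed continuous field of compact operators. In particular \eqref{eq:u2} gives
\begin{equation}\label{eq:destab}
\|\dbar\pi\|^2\le\int_X\tr(\pi\Phi).
\end{equation}

Next let $\zeta=[\zeta_i]$, where the $\zeta_i$ are $(0,1)$-forms, bounded in $C^2$, with coefficients of bounded rank. Such forms $\zeta$ are dense in $L^2$. By \eqref{eq:test} and \eqref{eq:u3},
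\[
\langle\dbar\pi,(1-\pi_\eta)\zeta\rangle=\lim_i\big\langle u_i,\dbar^*((1-J_\eta u_i)\zeta_i)\big\rangle=\lim_i\big\langle(1-J_\eta u_i)\dbar u_i,\zeta_i\big\rangle=O(\eta).
\]
So $(1-\pi)\dbar\pi=0$. By Theorem \ref{thm:reg}, \eqref{eq:CW} and \eqref{eq:destab}, $\pi$ defines a coherent subsheaf $S$ of $\hat\E$ with $\deg S\ge\theta r$.

\emph{Step 3. Return to $\E$.} Consider the map $S\to\OO(\E)$ given by $\hat\E=\E\oplus\E^\perp$. Suppose that it is zero. Then $\tr(\pi A)=0$ for every compact endomorphism $A$ of $\E$. Taking $A=\Phi$ in \eqref{eq:test} and using \eqref{eq:u2}, we get $\lim_i\|\dbar u_i\|=0$. Taking $A=R^*R$ and using $u_i^2\le u_i$, we get $\lim_i\|Ru_i\|=0$. Then \eqref{eq:gap} gives $\lim_i\|u_i\|=0$, contrary to \eqref{eq:u1}.

So the map is nonzero. Its kernel $S_0$ is coherent: locally it is the intersection of the kernels of the coordinate maps $S\to\OO$, and a decreasing sequence of saturated subsheaves stabilizes. Now $S_0$ lies in $\E^\perp$, where $\Phi=0$. By Lemma \ref{lem:CW}, $\deg S_0\le\theta\rk S_0$. Thus $S/S_0$ is a nonzero coherent subsheaf of $\E$ of slope at least $\theta$. This contradicts the hypothesis.
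\end{proof}

A weak limit of the $H_\ep$ satisfies only a differential inequality. The next proposition recovers the equation.

\begin{prop}\label{prop:comp}
Let $\E$ be slope $\theta$-stable. If $\K_{H_-}\le\theta\le\K_{H_+}$ and $H_-^{-1}H_+-1$ is compact, then $H_-\le H_+$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:energy} with $K'=H_-$ and $H=H_+$. The endomorphism $u$ is nonnegative for both metrics. So the left side of \eqref{eq:energy} is the sum of the integrals of $\tr(u(\K_{H_-}-\theta))\le0$ and $\tr(u(\theta-\K_{H_+}))\le0$. Hence both functions vanish and $\dbar u=0$. Being self-adjoint, $u$ is parallel. Its range is a parallel subbundle of finite rank on which $\K_{H_-}=\theta$. By stability the range is zero. This holds for every cutoff, so $s\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We begin with (2). Here $\E$ has infinite rank, or is zero. Conditions \eqref{eq:mac} and \eqref{eq:gap} pass to the dual. Theorem \ref{thm:C0}, applied to $\E$ and to $\E^*$, gives $C^{-1}K\le H_\ep\le CK$. Thus $\K_{H_\ep}-\theta=O(\ep)$. By Lemma \ref{lem:grad} and elliptic estimates, $H_\ep$ is bounded in every $C^k$. Let $\ep_i\to0$ and define, by weak operator limits,
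\[
H_-=\lim_iH_{\ep_i},\qquad H_+=\big(\lim_iH_{\ep_i}^{-1}\big)^{-1}.
\]
Lemma \ref{lem:weak}, on $\E$ and on $\E^*$, gives $\K_{H_-}\le\theta\le\K_{H_+}$. The function $H\mapsto\langle H^{-1}\xi,\xi\rangle$ is weakly lower semicontinuous, so $H_+\le H_-$.

The eigenvalues of $s$ are Lipschitz functions on $X$, uniformly in $\ep$. So Lemma \ref{lem:DG} and its dual bound the number of eigenvalues outside $[-t,t]$ at every point, uniformly in $\ep$. Hence $e^{\pm s}-1$ is the sum of an operator of bounded rank and one of norm $O(t)$. This property passes to weak limits, and $t>0$ is arbitrary. Therefore $K^{-1}H_\pm-1$ are compact. Proposition \ref{prop:comp} now gives $H_-=H_+$, and this metric is Hermitian--Einstein. The same proposition gives uniqueness.

We turn to (1). Suppose that $H$ is Hermitian--Einstein with constant $\theta$. By Lemma \ref{lem:CW} for $H$, coherent subsheaves have slope at most $\theta$. If a saturated one has slope $\theta$, its projection is parallel, so it is a holomorphic direct summand. The same holds on $\E^*$.

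Conversely, let $\E$ be slope $\theta$-polystable. If $\pi$ is the $K$-orthogonal projection onto a saturated subsheaf of slope $\theta$ and rank $r$, then $\|\dbar\pi\|^2=\int\tr(\pi\Phi)\le\sigma(r)$. By \eqref{eq:gap}, $r\le C\sigma(r)+C$, so $r$ is bounded. Choose such a subsheaf $V$ of maximal rank, or $V=0$ if there is none. Then $\E=V\oplus\E'$. The bundle $V$ is polystable of slope $\theta$ in the usual sense, so it is Hermitian--Einstein by \cite{UY}. The bundle $\E'$ is slope $\theta$-stable. Indeed, a subsheaf of $\E'$ or $\E'^*$ violating stability would yield a further summand of slope $\theta$, against the maximality of $V$.

It remains to check the hypotheses for $K|_{\E'}$. Let $\Pi$ be the orthogonal projection onto $\E'$. Then $\dbar\Pi$ has bounded rank. So the mean curvature of $\E'$ differs from the compression of $\K_K$ by an operator of bounded rank, and \eqref{eq:mac} holds. If $u$ is an endomorphism of $\E'$, extended by zero on $\ker\Pi$, then its $\dbar$-derivatives in $\E'$ and in $\E$ differ by $u\,\dbar\Pi$. So \eqref{eq:gap} holds on $\E'$ with a larger $R$. Now apply (2) to $\E'$.
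\end{proof}

\section{Hermitian--Einstein Hilbert bundles on projective manifolds}\label{sec:exist}

Let $(X,\omega)$ be as in Theorem \ref{thm:C}, and let $W=\ell^2$.

\begin{prop}\label{prop:interval}
There is $\mu\in\R$ such that, for all small $t>0$, there is a Hermitian--Einstein Hilbert bundle with constant $\mu-t^2$ which satisfies \eqref{eq:gap} with $R=0$.
\end{prop}

\begin{proof}
\emph{Step 1. A stable bundle.} Choose a very ample line bundle $A$ with $c_1(A)$ proportional to $[\omega]$ and $h^0(A)\ge n+2$. Choose $n+1$ sections without common zero. They define a finite surjection $X\to\mathbb P^n$ and an exact sequence
\[
0\to A^{-1}\xrightarrow{\ f\ }\OO^{n+1}\to V\to0 .
\]
The bundle $V$ is the pullback of the stable bundle $T_{\mathbb P^n}(-1)$. Pullback by a finite morphism preserves slope polystability in characteristic zero \cite[Lemma 3.2.3]{HL}, so $V$ is polystable. Since $n\ge2$, Kodaira vanishing gives $H^0(V)=\C^{n+1}$. An endomorphism of $V$ therefore lifts to a matrix which preserves every line of $\C^{n+1}$, so it is scalar. Thus $V$ is stable. Give it a Hermitian--Einstein metric, and put $\mu=\mu(V)$.

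The kernel of the composite
\[
\Hom(A^{-1},\OO^{n+1})\to\Hom(A^{-1},V)\to H^1(\End V)
\]
consists of the maps $Mf$ with $M$ a constant matrix. So its image has dimension at least $(n+1)(h^0(A)-n-1)\ge2$. Choose $f_1,f_2\in\Hom(A^{-1},\OO^{n+1})$ whose images have harmonic representatives $\beta_1,\beta_2$ that are orthonormal for $(\rk V)^{-1}\int_X\tr$.

\emph{Step 2. Deformation with operator coefficients.} For a small pair $T=(T_1,T_2)$ of operators on $W$, the cokernel of $f\otimes1-\sum f_k\otimes T_k$ is a holomorphic Hilbert bundle. Fix a smooth splitting $\OO^{n+1}=A^{-1}\oplus V$, and let $\beta_0$ be the $(0,1)$-form representing the extension. The image of our map is the graph of some $\Gamma(T):A^{-1}\otimes W\to V\otimes W$. So the cokernel is $V\otimes W$ with the operator $\dbar-\Gamma(T)\beta_0$. After a gauge transformation which is affine in $T$, this operator is $\dbar+a(T)$, with $a$ analytic in $T$ and
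\begin{equation}\label{eq:aT}
a(T)=\beta_1\otimes T_1+\beta_2\otimes T_2+O(|T|^2).
\end{equation}
For $a=\sum a_jd\bar z_j$, the Chern connection of $\dbar+a$ and the fixed product metric has mean curvature
\[
\mu+\sum_j(\nabla_ja_j+\nabla_{\bar j}a_j^*)+\sum_j[a_j,a_j^*].
\]
Let $P=(\rk V)^{-1}\int_X\tr_V$, which takes values in the operators on $W$. We make the usual reduction to a moment map. Apply a complex gauge transformation $e^\gamma$ with $\gamma=\gamma^*\in C^{2,1/2}$ and $P\gamma=0$. At $T=0$, $\gamma=0$, the derivative in $\gamma$ of the mean curvature is a multiple of the Laplacian of $\End V$, tensored with the identity. Since $V$ is simple, this is an isomorphism onto the self-adjoint sections of class $C^{1/2}$ in $\ker P$. The implicit function theorem gives $\gamma(T)$ for which the mean curvature is $\mu+1\otimes m(T)$, with $m(T)$ a self-adjoint operator on $W$. As the $\beta_k$ are harmonic, $\gamma(T)=O(|T|^2)$. So \eqref{eq:aT} still holds for the transformed $a(T)$, in $C^{1,1/2}$. The map $P$ kills the terms linear in $a$, and we get
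\[
m(T)=[T_1,T_1^*]+[T_2,T_2^*]+O(|T|^3).
\]

\emph{Step 3. Shifting the slope.} Let $v_1,v_2$ be isometries of $W$ with $v_1v_1^*+v_2v_2^*=1$, as in \cite{Cun}. Put $\Psi(y)=\sum v_kyv_k^*$, so that $\Psi$ has norm one. For small self-adjoint $y$, take $T_k=t\,v_k(1+y)^{1/2}$. Then $t^{-2}m(T)$ is smooth in $(t,y)$, and
\[
t^{-2}m(T)=-1+(\Psi-2)y+O(t).
\]
Since $\Psi-2$ is invertible, there is $y=O(t)$ with $m(T)=-t^2$. The resulting metric is smooth by elliptic regularity. It is Hermitian--Einstein with constant $\mu-t^2$.

\emph{Step 4. Non-amenability.} Write a Hilbert--Schmidt endomorphism as $u=1\otimes u_0+u'$ with $Pu'=0$. Then
\[
\dbar u+[a,u]=\dbar u'+t\sum_k\beta_k\otimes[v_k,u_0]+O\big(t\|u'\|+t^2|u_0|_2\big)
\]
in $L^2$. The first two terms are orthogonal, and $\|\dbar u'\|\ge c\|u'\|$. We have $\sum|v_ku_0|_2^2=2|u_0|_2^2$ and $\sum|u_0v_k|_2^2=|u_0|_2^2$. Hence $\sum|[v_k,u_0]|_2^2\ge(\sqrt2-1)^2|u_0|_2^2$. For small $t$ it follows that $\|\dbar u+[a,u]\|\ge c't\|u\|$.
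\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Hilbert tensor products and duals show that the constants of nonzero Hermitian--Einstein Hilbert bundles form a subgroup of $\R$. It contains an interval, so it is all of $\R$. We can therefore choose $\F'=\F_1\otimes\F_2$ with constant $\theta$, where $\F_1$ comes from Proposition \ref{prop:interval}. Regard a Hilbert--Schmidt endomorphism $u$ of $\F'$ as a Hilbert--Schmidt map $\tilde u:\F_2^*\otimes\F'\to\F_1$, and put $v=(\tilde u\tilde u^*)^{1/2}$. Then $|v|_2=|u|_2$. The inequality $\big||A|-|B|\big|_2\le\sqrt2\,|A-B|_2$ of \cite{AY} gives $\|\nabla v\|\le\sqrt2\|\nabla u\|$. So $\F'$ inherits \eqref{eq:gap} with $R=0$.

Let $\mathcal B$ be the separable $C^*$-algebra generated by the holonomies of $\F'$ at a base point. Trivialize $\F'$ over small balls by parallel transport, first along a fixed path to the centre and then radially. The transition functions and connection forms then take values in $\mathcal B$. Apply to them an irreducible representation of $\mathcal B$. We obtain a Hilbert bundle $\F$ with a unitary connection of irreducible holonomy, whose curvature has type $(1,1)$ and whose mean curvature is $\theta$. It is holomorphic by the Koszul--Malgrange theorem \cite{KM}, in the operator-valued form used in \cite[Section 8]{LM25}.
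\end{proof}

\section{Final remarks}\label{sec:final}

We show that neither hypothesis of Theorem \ref{thm:B} can be omitted. Both examples are slope $0$-stable and have no Hermitian--Einstein metric with constant $0$. In particular, coherent subsheaves cannot replace chains in Theorem \ref{thm:A}.

Let $X$ be a curve with a metric of constant curvature, and let $p:Y\to X$ be an infinite covering. Let $\varphi\ge0$ be a smooth proper function on $Y$ such that $\Delta\varphi$ and all its derivatives are bounded. Let $\E$ be the $\ell^2$ direct image of the trivial line bundle with metric $e^{-\varphi}$. Solving $\Delta\psi=\Delta\varphi$ locally with uniform bounds gives holomorphic frames in which $\E$ is a Hilbert bundle in our sense. Its mean curvature $\Phi$ is multiplication by $\Delta\varphi$.

The sheets of $p$ give local line subbundles. Follow them through $N$ balls of a fixed radius, starting at $o\in Y$. By \eqref{eq:green}, this chain has degree $\int\varphi\,d\nu_N-\varphi(o)$, where $\nu_N$ is the law of the $N$-step spherical random walk. In both examples $Y$ is homogeneous and noncompact, so $\nu_N$ escapes to infinity. The degrees are unbounded, and $\E$ has no Hermitian--Einstein metric with constant $0$.

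\subsection{The Macaev condition}
Let $X$ have genus at least two, let $Y$ be the hyperbolic plane, and let $d$ be the distance to $o$. Take the radial function with $\varphi(o)=0$ and $\Delta\varphi=\eta(1+d^2)^{-1/2}$. It grows like $\log d$. Counting lattice points gives $a_k=O(1/\log k)$, which just fails to imply \eqref{eq:mac}.

The spectrum of $Y$ has positive bottom. Kato's inequality, applied to the norms of the columns of $u$, gives $\|u\|^2\le C\|\dbar u\|^2$ with $C$ independent of $\eta$. So \eqref{eq:gap} holds. By Lemma \ref{lem:CW}, coherent subsheaves of $\E$ and of $\E^*$ have slope at most $\eta-1/C$. Thus $\E$ is slope $0$-stable for small $\eta>0$.

\subsection{Non-amenability}
Let $X=\C/(\Z+\sqrt{-1}\Z)$ and $Y=\C/\Z$. Take $\varphi=\frac14\log(1+y^2)$, where $y=\operatorname{Im}z$. Then $a_k=O(k^{-2})$, so \eqref{eq:mac} holds.

Suppose that $\E$ or $\E^*$ has a coherent subsheaf of nonnegative slope. Then it has a stable one, $S$. The inclusion gives a nonzero holomorphic section $e$ of $p^*S^*$ with $\int_Y|e|^2e^{\mp\varphi}<\infty$. For the Hermitian--Einstein metric of $S^*$, the function $|e|^2$ is subharmonic. Its mean over horizontal circles is therefore convex in $y$, and is bounded below by a positive constant on a half line. This is impossible, because $(1+y^2)^{-1/4}$ is not integrable. So $\E$ is slope $0$-stable.

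\end{document}
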